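# Creeping waves and searchlight beams at a boundary inflection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a whispering gallery wave that reaches a point where the curvature of a sound-soft boundary changes sign. For Popov's model equation we prove that the wave turns into a creeping wave and a beam along the tangent. The conversion coefficients form a Gram matrix whose leading principal minors all equal one. This establishes, with the sharp rate, the decay of the boundary flux that Popov assumed in 1986, and it justifies the searchlight expansion to all orders. For the Helmholtz equation with wave number $k$ we show that the model gives the far field with a relative error $O(k^{-1/5})$.

## 1. Introduction

Whispering gallery waves are high frequency waves that follow a concave boundary, confined between the boundary and a fold caustic. Their counterparts on a convex boundary are creeping waves, which radiate and decay. Both are described by Airy functions, and both descriptions fail at an inflection point. Popov [12] showed formally that near such a point the field obeys, in stretched coordinates,

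$$i\psi_t=-\tfrac12\psi_{xx}-tx\,\psi,\quad x>0,\qquad \psi(0,t)=0.\tag{1.1}$$

The boundary is concave for $t<0$ and convex for $t>0$, and the tangent at the inflection point is the curve $x=t^3/6$. The problem is to determine what becomes of an incoming mode as $t\to+\infty$.

Existence, smoothness and the behaviour as $t\to-\infty$ are well understood [13, 2]. Much less is known after the inflection. Babich and Smyshlyaev [1] proposed a formal "searchlight" expansion near the tangent and, under a further assumption, arrived at creeping waves. Popov [14] expressed the searchlight amplitude in terms of the flux $f(t)=\psi_x(0,t)$, assuming that

$$\int_1^\infty t^p|f(t)|\,dt<\infty\qquad\text{for all }p.\tag{1.2}$$

Smyshlyaev [16] proved that $tf\in L^2(1,\infty)$. The strongest result so far is that of Smyshlyaev and Kamotski [17], who list (1.2) as unproved. They justify the leading searchlight term in $L^2$, without a rate, with an amplitude $G$ such that $G\in H^1$ and $\eta G\in L^2$. The known contour integral solutions capture parts of the picture but do not solve the boundary value problem [7, 6]. We know of no proof that a creeping wave appears, and of no error estimate that links the outgoing field of (1.1) to the Helmholtz equation.

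Here we settle these questions. Let $-\nu_1>-\nu_2>\cdots$ be the zeros of $\mathrm{Ai}$, let $e_j(\xi)=\mathrm{Ai}(\xi-\nu_j)/\mathrm{Ai}'(-\nu_j)$, and set

$$z=-2t,\qquad \sigma=\tfrac{3i}{20}z^{5/3},\qquad W_j(x,t)=z^{1/6}e^{\nu_j\sigma}e_j(z^{1/3}x).$$

For $t<0$ this is the $j$-th whispering gallery mode. For $t>0$ we take $z=2te^{-i\pi}$, and $W_j$ is then the $j$-th creeping wave. Let $\psi_j$ be the smooth solution of (1.1), rapidly decreasing in $x$, with $\|\psi_j-W_j\|_{L^2}\to0$ as $t\to-\infty$. Since (1.1) conserves the $L^2$ inner product, the $\psi_j$ are unique and orthonormal.

**Theorem 1.1.** *Each $\psi_j$ extends to an entire function of $(x,t)$. The integrals*

$$c_{jm}=\int_0^\infty\psi_j(e^{i\pi/5}r,0)\,\overline{\psi_m(e^{i\pi/5}r,0)}\,dr$$

*converge, and $\det(c_{jm})_{j,m\le J}=1$ for every $J$.*

*Let $\psi=\sum_{j\le J}b_j\psi_j\ne0$ and $C_n=\sum_jb_jc_{jn}$. Let $m\le J$ be the first index with $C_m\neq0$. Then, as $t\to+\infty$,*

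$$\psi_x(0,t)=z^{1/2}e^{\nu_m\sigma}\big(C_m+O(t^{-5/3})\big),\tag{1.3}$$

*and for each $L$, uniformly for $0\le x\le Lt^{-1/3}$,*

$$\psi(x,t)=C_mW_m(x,t)+O\big(t^{-3/2}|e^{\nu_m\sigma}|\big).\tag{1.4}$$

In particular $c_{11}=1$, so the first mode becomes the first creeping wave with coefficient exactly one. More generally, for each $J$ exactly one combination $\psi_J+\sum_{j<J}b_j\psi_j$ becomes the $J$-th creeping wave. Its coefficient is a quotient of two minors, so it too equals one. For every incoming mode,

$$|f(t)|\le Ct^{1/2}e^{-\mu t^{5/3}},\qquad \mu=\tfrac{3\sqrt3}{40}\,2^{5/3}\nu_1\approx0.964,\qquad t\ge1.$$

This proves (1.2), and the bound is attained for $j=1$. The next result describes the beam.

**Theorem 1.2.** *There is an entire function $G_j$, whose restriction to $\mathbb R$ is a Schwartz function of $L^2$ norm one, such that*

$$\psi_j(x,t)=t^{-1/2}e^{i\left(\frac{7t^5}{120}+\frac{\eta t^3}2+\frac{\eta^2t}2\right)}\big[e^{-\frac{i}{2t}\partial_\eta^2}G_j\big](\eta)+O\big(t^{1/6}e^{-\mu t^{5/3}}\big),\qquad \eta=\frac xt-\frac{t^2}6,$$

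*uniformly for $x\ge0$ and $t\ge1$. Expanding the bracket in powers of $1/t$ gives the searchlight series of [1], which is therefore valid to all orders.*

We finally return to the Helmholtz equation. Let $\Omega\subset\mathbb R^2$ be the exterior of a smooth compact obstacle. Let $\Gamma(s)$, $s_0\le s\le s_1$, be a boundary arc parameterized by arc length, with $s_0<0<s_1$. Its unit normal $\mathbf n$ points into $\Omega$, and $\Gamma''=\kappa\mathbf n$. We make two assumptions.

- **(H1)** $\kappa>0$ on $[s_0,0)$, $\kappa(0)=0$ and $\kappa'(0)=-1$. The half-line from $\Gamma(0)$ in the direction $\Gamma'(0)$ does not meet the obstacle again.
- **(H2)** For large $k$, outgoing solutions of $(\Delta+k^2)w=g$, $w|_{\partial\Omega}=0$, satisfy $\|\langle\mathbf x\rangle^{-1}w\|_{L^2}\le Ck^{-1}\|\langle\mathbf x\rangle g\|_{L^2}$.

The value of $\kappa'(0)$ only fixes the unit of length. Assumption (H2) is the standard nontrapping bound; see [11, 10]. In the coordinates $\mathbf x=\Gamma(s)+n\mathbf n(s)$, the classical whispering gallery wave is

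$$U_j=(2k^2\kappa)^{1/6}e_j\big((2k^2\kappa)^{1/3}n\big)\exp\Big(iks+i\nu_j(k/2)^{1/3}\int_s^0\kappa^{2/3}\Big),\qquad s<0.$$

We launch it with the source $F=2ik\chi_0'(s)\chi(n/n_0)U_j$. Here $\chi_0$ is smooth, zero near $s_0$ and one for $s\ge s_0/2$, $\chi$ is the cutoff of Section 2, and $n_0>0$ is small. Let $u$ be the outgoing solution of $(\Delta+k^2)u=F$, $u|_{\partial\Omega}=0$. Its far field is defined by $u\sim r^{-1/2}e^{ikr}u_\infty(\vartheta)$, in polar coordinates centred at $\Gamma(0)$ with $\vartheta=0$ along $\Gamma'(0)$.

**Theorem 1.3.** *Assume (H1) and (H2). For large $k$,*

$$\big\|u_\infty(\vartheta)-k^{1/5}G_j(k^{2/5}\vartheta)\big\|_{L^2(-\pi,\pi)}\le Ck^{-1/5}.$$

*Moreover, let $u^{\rm in}$ be the rescaling of $\psi_j$ defined in (5.4). For all $L,\delta'>0$, the $L^2$ norm of $u-u^{\rm in}$ on $\{s_0/2\le s\le Lk^{-1/5},\ 0<n<n_0\}$ is $O(k^{-3/10+\delta'})$.*

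We do not obtain closed forms for $G_j$, or for the individual $c_{jm}$ other than $c_{11}$. The creeping wave is established for (1.1) only, since its exponentially small tail lies below the error in Theorem 1.3.

The method shares two ingredients with the analysis of a fold caustic by Lafitte and Runborg [8]. They take a linear squared index, so that the exact field is an Airy function, and isolate its travelling parts by turning the argument with $\alpha=e^{i\pi/3}$. They then compare the field with a beam after a Fourier transform across the beam. Equation (1.1) is the paraxial form of their model, with a slope that changes sign, and the Airy modes no longer solve it. Our main step is to show that the rotation by $\alpha$ can still be performed on the exact solution. It makes the problem dissipative for $t>0$.

The same rotation is classical for convex obstacles [5]. The identity for the minors, and its proof by exterior powers, are modelled on results for multistate Landau–Zener systems [3, 15].

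Section 2 introduces notation. In Section 3 we construct the solution for complex $x$ and $t$, and in Section 4 we estimate it. Section 5 contains the beam approximation, and the theorems are proved in Section 6. Section 7 collects the facts about Airy functions that we use.

## 2. Preliminaries

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(0,\infty)$, and $\mathcal S_+$ for the Schwartz functions on $[0,\infty)$. We set $\langle t\rangle=(1+t^2)^{1/2}$. The positive constants $C,c,p$ may change from line to line and may depend on the mode numbers. The cutoff $\chi\in C_c^\infty(-2,2)$ equals one on $[-1,1]$.

Let $A=-\partial_\xi^2+\xi$ with the Dirichlet condition, and let $\mathcal Q=\{y\in H_0^1:\xi^{1/2}y\in L^2\}$ be its form domain. The operator $D=\xi\partial_\xi+\frac12$ is real and skew-symmetric. Popov's substitution $\xi=z^{1/3}x$, $\psi=z^{1/6}v(\xi,\sigma)$ turns (1.1) into

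$$v_\sigma=Av-\frac1{5\sigma}Dv,\qquad v(0,\sigma)=0,\tag{2.1}$$

and the flux becomes $f=z^{1/2}v_\xi(0,\sigma)$. We keep $\xi$ positive and let $\sigma=le^{i\gamma}$ vary on the Riemann surface of the logarithm. Then

$$\arg t=\frac{7\pi}{10}+\frac{3\gamma}5,\qquad \arg x=\frac\pi{10}-\frac\gamma5.\tag{2.2}$$

The incoming wave lives on the ray $\gamma=\pi/2$. Positive times correspond to $\gamma=-7\pi/6$, where $x\in\alpha\mathbb R_+$. Along any ray, a solution with values in $\mathcal S_+$ satisfies

$$\partial_lv=e^{i\gamma}Av-\frac1{5l}Dv,\qquad \tfrac12\partial_l\|v\|^2=\cos\gamma\,(Av,v).\tag{2.3}$$

We need one trace estimate. Let $|\sigma_0|\ge2$, and let $y$ be holomorphic for $|\sigma-\sigma_0|<1$ with values in $\mathcal Q$. If $y_\sigma=(A-\nu)y-\frac1{5\sigma}Dy+g$, then

$$|y_\xi(0,\sigma_0)|\le C_\nu\sup_{|\sigma-\sigma_0|<1}(\|y\|+\|g\|).\tag{2.4}$$

Indeed, Cauchy's estimate bounds $\|y_\sigma\|$. The equation is then an ODE in $\xi$ with bounded coefficients on $(0,1)$, and it bounds $y$ in $H^2(0,1)$.

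On the whole line, the fundamental solution of (1.1) is

$$K(x,t;x',t')=\frac{1}{\sqrt{2\pi i\tau}}\exp i\Big[\frac{(x-x')^2}{2\tau}+\frac{\tau\big(x(2t+t')+x'(t+2t')\big)}6-\frac{\tau^3(4t^2+7tt'+4t'^2)}{360}\Big],\tag{2.5}$$

where $\tau=t-t'$. This is checked by differentiation, and $K$ solves the transposed equation in $(x',t')$. For $x'=0$ the bracket equals

$$S(x,t,\tau)=\frac{x^2}{2\tau}+\frac{x\tau(3t-\tau)}6-\frac{\tau^3(15t^2-15t\tau+4\tau^2)}{360}.$$

## 3. Expression of the exact solution

We first construct the incoming wave in a sector of complex times. An integral representation then extends it to all $(x,t)$.

### 3.1. The incoming wave at complex times

**Lemma 3.1.** *Equation (2.1) has a solution $v_j$, holomorphic in $\Sigma=\{0<\gamma<\pi/2\}$ with values in $\mathcal Q$, such that*

$$\|e^{-\nu_j\sigma}v_j-e_j\|\le C/|\sigma|,\qquad \sigma\in\Sigma,\quad|\sigma|\ge1.\tag{3.1}$$

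*Proof.* Write $\nu=\nu_j$. We define $p_n\in\mathcal S_+$, with $p_n(0)=0$, by $p_0=e_j$ and

$$(A-\nu)p_{n+1}=(\tfrac15D-n)p_n.$$

By (P3) in Section 7, this is solvable when the right-hand side is orthogonal to $e_j$. For $n=0$ it is, as $(De_j,e_j)=0$. For $n\ge1$ we arrange it by adding a multiple of $e_j$ to $p_n$.

We seek $v_j=e^{\nu\sigma}\big(\sum_{n\le N}\sigma^{-n}p_n+y\big)$, with $N$ chosen below. Then $y$ must solve

$$y_\sigma=(A-\nu)y-\frac1{5\sigma}Dy+\sigma^{-N-1}b,\qquad b=(N-\tfrac15D)p_N.\tag{3.2}$$

Let $P_M$ be the orthogonal projection on the span of $e_1,\dots,e_M$. For $M\ge j$ we first solve (3.2) in the range of $P_M$, with $D$ and $b$ replaced by $P_MDP_M$ and $P_Mb$. Set $\Pi=P_{j-1}$, $Q=P_M-\Pi$ and $B=P_MDP_M-QDQ$. Then $\|B\|\le2\|D\Pi\|$ for all $M$, and the truncated system reads

$$y_\sigma=(A-\nu)y-\frac1{5\sigma}QDQy+g,\qquad g=\sigma^{-N-1}P_Mb-\frac1{5\sigma}By.$$

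Let $Y(\sigma)$ be a fundamental matrix of the homogeneous system on the range of $Q$. There $A-\nu\ge0$ and $QDQ$ is skew. Hence the norms of homogeneous solutions are nondecreasing along rays in $\Sigma$, and $\|Y(\sigma)Y(l\sigma)^{-1}\|\le1$ for $l\ge1$.

Given a holomorphic $g$ with $\|g\|\le|\sigma|^{-N-1}$ in $\Sigma$, a holomorphic solution is

$$\Pi y(\sigma)=-i\int_0^\infty e^{-ih(A-\nu)}\Pi g(\sigma+ih)\,dh,\qquad Qy(\sigma)=-\sigma\int_1^\infty Y(\sigma)Y(l\sigma)^{-1}Qg(l\sigma)\,dl.$$

Since $|\sigma+ih|^2\ge|\sigma|^2+h^2$ in $\Sigma$, we get

$$|\sigma|^N\|y\|\le\int_0^\infty(1+h^2)^{-(N+1)/2}dh+\frac1N.$$

The right-hand side tends to zero as $N\to\infty$. We can therefore fix $N$, independently of $M$, so that the map $y\mapsto g\mapsto y$ is a contraction in the norm $\sup_\Sigma|\sigma|^N\|y\|$. Its fixed point satisfies $\|y\|\le C|\sigma|^{-N}$, uniformly in $M$.

The truncated equation also gives

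$$\operatorname{Re}\sigma\,((A-\nu)y,y)=\operatorname{Re}(\sigma y_\sigma-\sigma^{-N}b,\,y).$$

By Cauchy's estimate, $y$ is thus bounded in $\mathcal Q$ on compact subsets of $\Sigma$, uniformly in $M$. By Montel's theorem, a subsequence converges weakly to a holomorphic $\mathcal Q$-valued function with the same bound.

The limit satisfies (3.2) when tested against finite combinations $\phi$ of the $e_n$. By (P2), $|(y,D\phi)|\le C\|y\|_{\mathcal Q}\|A\phi\|$, so it does so for all $\phi\in C_c^\infty(0,\infty)$. Smoothness in $\xi\ge0$ follows from the equation. ∎

### 3.2. Integral representation

The flux $f=z^{1/2}\partial_\xi v_j(0,\sigma)$ is holomorphic in the sector $\Sigma'=\{4\pi/5<\arg t<\pi\}$. By (2.4) and (3.1), on closed subsectors,

$$|f(t)|\le Ce^{C|t|^{5/3}},\qquad |t|\ge1.\tag{3.3}$$

**Lemma 3.2.** *Let $0<\delta<\pi/5$, $\arg t=\pi-\delta$ and $\arg x=\delta/3$. Then $\psi=z^{1/6}v_j$ is given by*

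$$\psi(x,t)=-\frac i2\int_0^{\infty e^{-i\delta}}\frac{e^{iS(x,t,\tau)}}{\sqrt{2\pi i\tau}}\,f(t-\tau)\,d\tau.\tag{3.4}$$

*Moreover, $f$ extends to an entire function.*

*Proof.* Let $x'$ lie on the ray of $x$, and let $\arg\tau=-\delta$. The three terms in the bracket of (2.5) have arguments $5\delta/3$, $\pi-5\delta/3$ and $\pi-5\delta$, all in $(0,\pi)$. Hence $K$ is a Gaussian in $x'$. Its norm is at most $Ce^{-c|\tau|^5}$ for $|\tau|\ge1$, and it tends to the Dirac measure at $x$ as $\tau\to0$. Integration by parts along the ray gives

$$\frac d{dt'}\int K(x,t;x',t')\psi(x',t')\,dx'=-\frac i2K(x,t;0,t')f(t').$$

We integrate in $t'$ from infinity to $t$. The term at infinity vanishes by (3.1), and (3.4) follows.

Next we differentiate (3.4) in $x$ and let $x\to0$. The kernel $(x/\tau)(2\pi i\tau)^{-1/2}e^{ix^2/2\tau}$ is an approximate identity of mass one at $\tau=0$, and it contributes $f(t)/2$. We obtain

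$$f(t)=\frac1{6\sqrt{2\pi i}}\int_0^{\infty e^{-i\delta}}\tau^{1/2}(3t-\tau)e^{iS(0,t,\tau)}f(t-\tau)\,d\tau,\qquad t\in\Sigma'.$$

The term $-\tau^5/90$ dominates $S$ for large $\tau$. By (3.3), we may thus take $\delta=\pi/10$ for all $t\in\Sigma'$.

Fix $t_0$ with $\arg t_0=9\pi/10$, and consider the half-plane $\mathcal H=\{\operatorname{Re}((t-t_0)e^{i\pi/10})>0\}$. For $t\in\mathcal H\cap\Sigma'$ we deform the path of $t'=t-\tau$ so that it passes through $t_0$. This gives

$$f(t)=f_0(t)+\int_{t_0}^t(t-t')^{1/2}E(t,t')f(t')\,dt',$$

where $E$ is entire, and $f_0$ is holomorphic in $\mathcal H$ and bounded on bounded sets.

Picard iteration along the segments $[t_0,t]$ converges locally uniformly to a holomorphic solution in $\mathcal H$. By uniqueness for Volterra equations, it equals $f$ in the convex set $\mathcal H\cap\Sigma'$. The half-planes exhaust $\mathbb C$ as $|t_0|\to\infty$. ∎

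**Lemma 3.3.** *The function (3.4) extends to an entire function of $(x,t)$, which is $\psi_j$ for real arguments. For $t$ in a compact set and $\arg x$ in a compact subset of $(-\pi/10,2\pi/5)$,*

$$|\psi_j(x,t)|\le Ce^{-c|x|^{5/3}}.\tag{3.5}$$

*The function $v_j$ continues holomorphically, with values in $\mathcal S_+$, to $-3\pi/2<\gamma<\pi$, and (3.1) holds for $0\le\gamma\le\pi/2$.*

*Proof.* Put $\tau=\omega^2$ in (3.4). The integrand becomes a constant times $e^{iS(x,t,\omega^2)}f(t-\omega^2)$, which is even in $\omega$ and holomorphic for $\omega\ne0$.

For arbitrary $t$ and $x\neq0$, we let the path leave the origin in the direction $\arg x-\pi/4$. It then follows the unit circle to $\arg\omega=-\pi/20$ and goes radially to infinity. The integral is locally holomorphic in $(x,t)$. A full turn of $x$ adds a loop around the origin, which contributes nothing because the integrand is even. The integral is also bounded as $x\to0$, so it is entire.

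It agrees with $\psi$ on the products of rays in Lemma 3.2. By the identity theorem it solves (1.1), with flux $f$.

Now let $\theta=\arg x\in(-\delta/2,2\delta)$, with $0<\delta<\pi/5$. These intervals cover $(-\pi/10,2\pi/5)$. We may use the path $\tau=he^{-i\delta}$, $h>0$. With $r=|x|$ and $t$ bounded,

$$\operatorname{Im}S\ge\frac{r^2}{2h}\sin(2\theta+\delta)+\frac{rh^2}6\sin(2\delta-\theta)+\frac{h^5}{90}\sin5\delta-C(rh+h^4+1).$$

All three sines are positive. The term $Crh$ is absorbed by $rh^2$ for large $h$, and by $r^2/h$ and a constant for bounded $h$. Hence $\operatorname{Im}S\ge c(r^2/h+h^5)-C$. Since $r^2/h+h^5\ge r^{5/3}$, the bound (3.5) follows from (3.3).

By (2.2), (3.5) and Cauchy's estimates, $v_j$ continues as stated, and (3.1) extends to the closed quadrant by continuity. For $\gamma=\pi/2$ it says that $\|\psi-W_j\|\to0$ as $t\to-\infty$. Therefore $\psi=\psi_j$. ∎

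## 4. Solution estimates

### 4.1. Before the inflection

**Lemma 4.1.** *For $t\le0$ and all integers $n_1,n_2,n_3\ge0$,*

$$\|x^{n_1}\partial_x^{n_2}\partial_t^{n_3}\psi_j(\cdot,t)\|\le C\langle t\rangle^{(n_2+2n_3-n_1)/3}.$$

*Proof.* Bounded times are covered by (3.5). For $\pi/2\le\gamma\le5\pi/6$, the norm $\|v_j\|$ is nonincreasing in $l$ by (2.3). Together with (3.1) and (2.4), this gives

$$|f(t')|\le C|t'|^{1/2}e^{\nu_j|\operatorname{Re}\sigma(t')|}\qquad\text{for large }|t'|,\quad \tfrac{3\pi}4\le\arg t'\le\tfrac{11\pi}{10}.$$

Let $T$ be large, $|t+T|\le T^{-2/3}$ and $x>0$. We use (3.4) with $\tau=T^{-2/3}\lambda e^{-i\pi/10}$, $\lambda>0$. Every monomial of $S$ then has a positive imaginary part, and

$$\operatorname{Im}S\ge c\big(T^{2/3}x^2/\lambda+\lambda^3\big).$$

Moreover, $|\operatorname{Re}\sigma(t-\tau)|\le|\sigma(t-\tau)-\sigma(-T)|\le C(1+\lambda)^{5/3}$. Consequently,

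$$|\psi_j(x,t)|\le CT^{1/6}\exp\big(-c(T^{1/3}x)^{3/2}\big).$$

Cauchy's estimate in the disc $|t+T|\le T^{-2/3}$ bounds the $t$-derivatives. Equation (1.1) then bounds the even $x$-derivatives, and interpolation bounds the odd ones. ∎

### 4.2. The conversion coefficients

For $\sigma=le^{i\gamma}$, let $\sigma^*=le^{i(-\pi-\gamma)}$ be its reflection in the ray $\gamma=-\pi/2$.

**Lemma 4.2.** *For $-3\pi/2<\gamma<\pi/2$,*

$$(v_j(\sigma),v_m(\sigma^*))=c_{jm}.\tag{4.1}$$

*Moreover, $\det(c_{jm})_{j,m\le J}=1$.*

*Proof.* The left-hand side of (4.1) is holomorphic in $\sigma$. On the ray $\gamma=-\pi/2$ we have $\sigma^*=\sigma$, and the generator in (2.3) is skew. The left-hand side is therefore constant on that ray, and hence everywhere. On that ray $\arg x=\pi/5$, and letting $l\to0$ identifies the constant as $c_{jm}$.

Next let $V=v_1\wedge\dots\wedge v_J$. It solves (2.1) with $A$ and $D$ replaced by the sums $A_J$ and $D_J$ of their actions on the factors. Both operators are real, $D_J$ is skew, and $A_J\ge\Lambda:=\nu_1+\dots+\nu_J$ on antisymmetric functions.

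On the ray $\gamma=0$ the conjugate $\overline V$ is thus also a solution. The function $Z=e^{-\Lambda l}(V-\overline V)$ satisfies

$$\tfrac12\partial_l\|Z\|^2=((A_J-\Lambda)Z,Z)\ge0.$$

By (3.1), $Z\to0$ as $l\to\infty$, so $Z=0$. Hence $V$ is real on $\gamma=0$, and Schwarz reflection gives $\|V(le^{-i\pi/2})\|=\|V(le^{i\pi/2})\|$. The square of the first norm is $\det(c_{jm})$. The second norm is one, since the $\psi_j$ are orthonormal. ∎

### 4.3. After the inflection

**Lemma 4.3.** *Let $b_j$, $C_n$ and $m$ be as in Theorem 1.1, and set $w=e^{-\nu_m\sigma}\sum_jb_jv_j$. For $l\ge1$ and $\gamma$ in a compact subset of $(-3\pi/2,-\pi)$,*

$$\|w-C_me_m\|+|w_\xi(0,\sigma)-C_m|\le C/l.$$

*Proof.* For these $\gamma$ we have $\sigma^*\in\Sigma$ and $\overline{\sigma^*}=-\sigma$. Inserting (3.1) in (4.1) gives

$$(w,e_n)=O(\|w\|/l)\quad(n<m),\qquad (w,e_m)=C_m+O(\|w\|/l).\tag{4.2}$$

Since $\cos\gamma<0$, it follows that

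$$\tfrac12\partial_l\|w\|^2=\cos\gamma\,((A-\nu_m)w,w)\le C\|P_{m-1}w\|^2\le Cl^{-2}\|w\|^2.$$

Thus $w$ is bounded, and (4.2) gives $P_mw=C_me_m+O(1/l)$.

For $w^\perp=w-P_mw$, the skew-symmetry of $D$ yields

$$\tfrac12\partial_l\|w^\perp\|^2\le(\nu_{m+1}-\nu_m)\cos\gamma\,\|w^\perp\|^2+\frac{\|DP_mw\|}{5l}\|w^\perp\|.$$

Hence $\|w^\perp\|\le C/l$. Finally, we apply (2.4) to $y=w-C_me_m$, for which $g=-C_mDe_m/(5\sigma)$. ∎

By (2.2), the sector in this lemma is $-\pi/5<\arg t<\pi/10$. Cauchy's estimate on discs of radius $t^{-2/3}$ shows that the flux of each $\psi_j$ satisfies

$$|f(t)|\le Ct^{1/2}e^{-\mu t^{5/3}},\qquad |f^{(n)}(t)|\le C_nt^{p_n}e^{-\mu t^{5/3}},\qquad t\ge1,\tag{4.3}$$

for some constants $C_n$ and $p_n$.

## 5. Construction of the beam approximation

### 5.1. The searchlight

For $a\in\mathcal S(\mathbb R)$ we define

$$\varphi(\zeta,t)=\frac1{\sqrt{2\pi}}\int a(q)e^{iq\zeta-iq^2t/2}dq,\qquad \psi^+(x,t)=e^{i(xt^2/2-t^5/40)}\varphi\big(x-\tfrac{t^3}6,t\big).\tag{5.1}$$

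Then $2i\varphi_t+\varphi_{\zeta\zeta}=0$, and $\psi^+$ solves the equation in (1.1) on the whole line. Every solution that is of Schwartz class in $x$ has this form. Integration by parts shows that, for all $\beta$ and $N$,

$$|\partial^\beta\varphi(\zeta,t)|\le C(1+|\zeta|/\langle t\rangle)^{-N}.\tag{5.2}$$

**Lemma 5.1.** *There is $a\in\mathcal S(\mathbb R)$, entire and of $L^2$ norm one, such that $\psi^b=\psi_j-\psi^+$ satisfies, for $x\ge0$ and $t\ge1$,*

$$|\psi^b|\le Ct^{1/6}e^{-\mu t^{5/3}},\qquad |x^{n_1}\partial_x^{n_2}\partial_t^{n_3}\psi^b|\le Ct^pe^{-\mu t^{5/3}}.$$

*In the second bound, $C$ and $p$ depend on $n_1,n_2,n_3$.*

*Proof.* Extended by zero to $x<0$, the function $\psi_j$ satisfies

$$(i\partial_t+\tfrac12\partial_x^2+tx)\psi_j=\tfrac12f(t)\delta(x).$$

By Duhamel's principle, the same equation is solved by

$$\psi^b(x,t):=\frac i2\int_t^\infty K(x,t;0,t')f(t')\,dt'.$$

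Since $|K|=(2\pi(t'-t))^{-1/2}$, the first bound follows from (4.3).

For the second bound we write

$$\psi^b=\int_0^\infty h^{-1/2}e^{-ix^2/2h}g(x,t,h)\,dh.$$

Here $g$ is a constant times $f(t+h)e^{iS_1}$, where $S_1$ is a real polynomial of degree one in $x$. By (4.3),

$$|\partial_t^{n}\partial_h^{N}g|\le C\langle x\rangle^{n+N}(t+h)^pe^{-\mu(t+h)^{5/3}}.$$

For $|x|\ge1$ we integrate by parts $N$ times with the operator $(2h^2/ix^2)\partial_h$, which preserves $e^{-ix^2/2h}$. This gives, for all real $x$,

$$|\partial_t^n\psi^b|\le C\langle x\rangle^{n-N}t^pe^{-\mu t^{5/3}}.$$

The $x$-derivatives on each half-line are then bounded by the equation and interpolation.

The difference $\psi^+=\psi_j-\psi^b$ solves the homogeneous equation on the whole line, and all its $t$-derivatives decrease rapidly in $x$. By the equation it is of Schwartz class, so it has the form (5.1). Letting $t\to\infty$ shows that $\|a\|_{L^2}=1$.

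To see that $a$ is entire, set $\Phi=q^2t/2+qt^3/6+t^5/40$ and

$$\hat\psi(q,t)=\frac1{\sqrt{2\pi}}\int_0^\infty\psi_j(x,t)e^{i\Phi-i(q+t^2/2)x}dx.$$

By (1.1), $\hat\psi_t=-ife^{i\Phi}/(2\sqrt{2\pi})$, and by the bounds above $\hat\psi(q,t)\to a(q)$. Thus

$$a(q)=\hat\psi(q,0)-\frac i{2\sqrt{2\pi}}\int_0^\infty f(t)e^{i\Phi}dt,$$

which is a formula of the type used in [14]. The first term is entire by (3.5). In the second we may rotate the path to $\arg t=\pi/20$, by Lemma 4.3. There $|e^{it^5/40}|=e^{-c|t|^5}$, so this term is entire too. ∎

### 5.2. The boundary layer

We shrink $s_1$ so that $\kappa(s)/s<0$ on the whole arc. As in Langer's method [9], we define a function $h$, with the sign of $s$, by

$$\tfrac35|h(s)|^{5/3}=\Big|\int_0^s|\kappa|^{2/3}\Big|,\qquad\text{and set}\quad \rho=(h')^{-1/2}.\tag{5.3}$$

Writing $\kappa=-s\tilde\kappa$, we have $h=s\big(\frac53\int_0^1(\lambda\tilde\kappa(\lambda s))^{2/3}d\lambda\big)^{3/5}$. Hence $h$ is smooth, $h'>0$, $h'(0)=1$ and $\kappa\rho^3=-h$. We let

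$$u^{\rm in}=k^{3/10}\rho^{-1/2}e^{iks+ik\rho'n^2/2\rho}\,\psi_j(x,t),\qquad x=k^{3/5}n/\rho,\quad t=k^{1/5}h(s).\tag{5.4}$$

**Lemma 5.2.** *For each $s$,*

$$\|(\Delta+k^2)u^{\rm in}\|_{L^2(0<n<2n_0)}\le Ck^{4/5}\begin{cases}\langle t\rangle^{-2/3},&s\le0,\\ \langle t\rangle^p,&s\ge0.\end{cases}$$

*Moreover, $\|\chi(n/n_0)[\Delta,\chi_0]u^{\rm in}-F\|_{L^2}\le Ck^{2/3}$.*

*Proof.* With $H=1-\kappa n$ we have

$$\Delta=\partial_n^2-\kappa H^{-1}\partial_n+H^{-2}\partial_s^2+\kappa'nH^{-3}\partial_s.$$

Write $u^{\rm in}=e^{iks}V$. From (1.1) and (5.3) one obtains the exact identity

$$2ikV_s+V_{nn}-2k^2\kappa nV=-k^2n^2(\rho''/\rho)V.$$

Therefore

$$|(\Delta+k^2)u^{\rm in}|\le C\big(|V_{ss}|+|\kappa V_n|+(1+k|\kappa|)|nV_s|+(k^2n^2+k|n|)|V|\big).\tag{5.5}$$

Let $s\le0$. We estimate each term in $L^2(dn)$ by Lemma 4.1. A derivative $\partial_s$ contributes $k^{1/5}\langle t\rangle^{2/3}$, a derivative $\partial_n$ contributes $k^{3/5}\langle t\rangle^{1/3}$, and a factor $n$ contributes $k^{-3/5}\langle t\rangle^{-1/3}$. Also $|\kappa|\le Ck^{-1/5}\langle t\rangle$. The norm of (5.5) is thus at most

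$$C\big(k^{2/5}\langle t\rangle^{4/3}+k^{4/5}\langle t\rangle^{-2/3}\big),$$

which suffices because $\langle t\rangle\le Ck^{1/5}$. For $s\ge0$ the same count applies, with the polynomial bounds that follow from Lemma 5.1 and (5.2).

On the support of $\chi_0'$ we have $z^{1/3}x=(2k^2\kappa)^{1/3}n$ and $\sigma=i(k/2)^{1/3}\int_s^0\kappa^{2/3}$. By (3.1), $u^{\rm in}-U_j=O(k^{-1/3})$ in $L^2$ there. The count above gives $[\Delta,\chi_0]u^{\rm in}=2ik\chi_0'u^{\rm in}+O(k^{1/3})$, and the second claim follows. ∎

### 5.3. Matching

Let $(X,Y)$ be Cartesian coordinates at $\Gamma(0)$, along $\Gamma'(0)$ and $\mathbf n(0)$. From now on,

$$\epsilon=k^{-1/5},\qquad \tau=X/\epsilon,\qquad \zeta=Y/\epsilon^3,\qquad T=k^\delta,\quad 0<\delta<1/20.$$

Given $a_1\in\mathcal S(\mathbb R)$, we put $a^\epsilon=(a+\epsilon a_1)\chi(\cdot/T)$ and

$$u^{\rm out}=\frac{k^{3/10}}{\sqrt{2\pi}}\int a^\epsilon(q)\,e^{ik\left(X\sqrt{1-\epsilon^4q^2}+\epsilon^2qY\right)}dq.$$

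For large $k$ this is an exact solution of the Helmholtz equation in $\mathbb R^2$.

**Lemma 5.3.** *One can choose $a_1$ and $p$, independent of $k$ and $\delta$, so that the following hold for large $k$ and every $N$. In (ii) and (iii) we consider points of the layer $0\le s\le s_1$, $0\le n\le2n_0$ with $T\le\tau\le2T$.*

*(i) If $\tau\ge T$ and $|\zeta|\ge8T\tau$, then $u^{\rm out}$ and its gradient are $O(k^{-N}|\zeta|^{-N})$.*

*(ii) If $|\zeta|\ge16T^2$, then $u^{\rm in}$ and its gradient are $O(k^{-N})$.*

*(iii) If $|\zeta|\le16T^2$, then $|u^{\rm in}-u^{\rm out}|+k^{-1}|\nabla(u^{\rm in}-u^{\rm out})|\le Ck^{3/10}\epsilon^2T^p$.*

*Proof.* In (i), the $q$-derivative of the phase is $\zeta-\tau q(1-\epsilon^4q^2)^{-1/2}$. Its modulus is at least $|\zeta|/2$ for $|q|\le2T$, and the higher derivatives are $O(\tau)$. Repeated integration by parts proves (i), since $|\zeta|\ge k^\delta$.

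Let $u^+$ be (5.4) with $\psi^+$ in place of $\psi_j$. By Lemma 5.1, $u^{\rm in}-u^+$ and its gradient are $O(k^{-N})$ for $T\le\tau\le2T$. The tangent angle is $-s^2/2+O(s^3)$, so

$$X=s-\frac{s^5}{40}+\frac{ns^2}2+O(s^6+|ns^3|),\qquad Y=n-\frac{s^3}6+O(s^4).\tag{5.6}$$

For $T\le\tau\le2T$ this gives $|t|\le CT$ and $x-t^3/6=\zeta+O(\epsilon T^4+\epsilon T|\zeta|)$. Now (ii) follows from (5.2).

By (5.6) and Taylor's formula, the quantities $x$, $t$, $\rho$, $k(s-X)$ and $k\rho'n^2/2\rho$ are smooth functions of $(\epsilon,\zeta,\tau)$ down to $\epsilon=0$. Their derivatives are polynomially bounded in $(\zeta,\tau)$. At $\epsilon=0$ their values are

$$\zeta+\frac{\tau^3}6,\qquad \tau,\qquad 1,\qquad \frac{t^5}{40}-\frac{xt^2}2,\qquad 0.$$

The fourth value cancels the phase in (5.1). Hence $\phi=k^{-3/10}e^{-ikX}u^+$ satisfies

$$\phi=\varphi+\epsilon\varphi_1+O\big(\epsilon^2(1+|\zeta|+|\tau|)^p\big),\qquad |\zeta|+|\tau|\le CT^2,$$

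and this expansion may be differentiated. Here $\varphi_1$ is a combination of $\varphi$, $\varphi_\zeta$ and $\varphi_\tau$ with polynomial coefficients, so it is of Schwartz class in $\zeta$.

The bound (5.5) also holds for $u^+$. On compact sets of $(\zeta,\tau)$ it says that

$$2i\phi_\tau+\phi_{\zeta\zeta}+\epsilon^4\phi_{\tau\tau}=O(\epsilon^2).$$

The terms of order $\epsilon$ show that $2i\partial_\tau\varphi_1+\partial_\zeta^2\varphi_1=0$. So $\varphi_1$ is given by the first formula in (5.1) with some amplitude $a_1\in\mathcal S(\mathbb R)$. This defines $a_1$.

It remains to compare the Fourier integrals. We have $kX(\sqrt{1-\epsilon^4q^2}-1)=-q^2\tau/2+O(\epsilon^4q^4\tau)$, and both $a$ and $a_1$ decrease rapidly. Therefore

$$k^{-3/10}e^{-ikX}u^{\rm out}=\varphi+\epsilon\varphi_1+O(\epsilon^4T),\qquad T\le\tau\le2T,$$

and likewise for the first derivatives in $(\zeta,\tau)$. This proves (iii). ∎

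## 6. Proof of the main results

### 6.1. Proof of Theorem 1.1

The first statements are Lemmas 3.3 and 4.2. Since the determinant is nonzero, $C_1,\dots,C_J$ cannot all vanish. Positive times lie on the ray $\gamma=-7\pi/6$, so Lemma 4.3 gives (1.3).

The function $w$ in that lemma is entire in $\xi$, because $\psi$ is entire. Lemma A.1 therefore gives $w=C_me_m+O(t^{-5/3})$ for bounded complex $\xi$. Taking $\xi=\bar\alpha(2t)^{1/3}x$ yields (1.4). ∎

### 6.2. Proof of Theorem 1.2

Let $G_j=e^{-i\pi/4}a$, with $a$ from Lemma 5.1. Expanding the square in the free Schrödinger kernel gives

$$\varphi(\zeta,t)=t^{-1/2}e^{i\zeta^2/2t}\big[e^{-\frac i{2t}\partial_\eta^2}G_j\big](\zeta/t).$$

We insert this in (5.1) with $\zeta=\eta t$ and use Lemma 5.1. Since $G_j\in\mathcal S(\mathbb R)$, the Taylor expansion of the bracket in $1/t$ holds to every order, uniformly in $\eta$. ∎

### 6.3. Proof of Theorem 1.3

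Let $\ell(X)=c_0X^3/(1+X^2)$. By (H1) and (5.6), the set $\{X>0,\ |Y|\le2\ell(X)\}$ lies in $\Omega$ if $c_0$ is small. With $\beta=\chi(\tau/T)$ we define

$$u^{\rm app}=\chi_0(s)\chi(n/n_0)\,\beta\,u^{\rm in}+(1-\beta)\,\chi(Y/\ell(X))\,u^{\rm out}.$$

In the first term, $\beta$ is replaced by one for $s\le0$. The second term is taken to be zero for $X\le0$.

This function vanishes on $\partial\Omega$. By stationary phase it is outgoing, with far field

$$u^{\rm app}_\infty(\vartheta)=k^{1/5}e^{-i\pi/4}a^\epsilon(k^{2/5}\sin\vartheta)\cos\vartheta\quad\text{for }|\vartheta|<\pi/2,\tag{6.1}$$

and zero for other $\vartheta$. We estimate the parts of $g=(\Delta+k^2)u^{\rm app}-F$ in the norm $\|\langle\mathbf x\rangle\,\cdot\,\|_{L^2}$.

- **The boundary layer.** We integrate the bound of Lemma 5.2 over $t\le CT$, with $ds\le Ck^{-1/5}dt$. As $\langle t\rangle^{-4/3}$ is integrable, the result is $O(k^{7/10}T^p)$.
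- **The source.** The commutator with $\chi_0$ cancels $F$ up to $O(k^{2/3})$, by Lemma 5.2.
- **The cutoff in $n$.** On the support of its derivative, $x\ge ck^{3/5}$. The contribution is $O(k^{-N})$ by Lemmas 4.1 and 5.1 and by (5.2).
- **The cutoff in $Y$.** On the support of its derivative, $\tau\ge T$ and $|\zeta|\ge c_0T^2\tau/2\ge8T\tau$. The contribution is $O(k^{-N})$ by Lemma 5.3(i).
- **The matching region.** The commutator with $\beta$ acts on $\chi(n/n_0)u^{\rm in}-\chi(Y/\ell)u^{\rm out}$, and $|\nabla\beta|\le C/\epsilon$. The part where $|\zeta|\ge16T^2$ is $O(k^{-N})$. The rest has area $O(\epsilon^4T^3)$, and both cutoffs equal one on it. By Lemma 5.3(iii) it contributes $O(k\epsilon^{-1}\cdot k^{3/10}\epsilon^2\cdot\epsilon^2T^p)=O(k^{7/10}T^p)$.

In total $\|\langle\mathbf x\rangle g\|_{L^2}\le Ck^{7/10+p\delta}$, with $p$ independent of $\delta$. Let $w=u^{\rm app}-u$. By (H2) and Green's formula,

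$$\|\langle\mathbf x\rangle^{-1}w\|_{L^2}\le Ck^{-3/10+p\delta},\qquad \|w_\infty\|_{L^2}^2=\frac1k\operatorname{Im}\int_\Omega g\bar w\le Ck^{-3/5+2p\delta}.$$

We choose $\delta$ so that $p\delta\le\min(\delta',1/10)$. Since $a$ and $a_1$ are Schwartz functions, (6.1) differs from $k^{1/5}G_j(k^{2/5}\vartheta)$ by $O(\epsilon)$ in $L^2$. This proves the first estimate.

For small $n_0$ and $c_0$ and large $k$, we have $u^{\rm app}=u^{\rm in}$ on the set in the second estimate, by (H1). That estimate therefore follows as well. ∎

## 7. Properties of the Airy functions

The following facts rest on the Airy equation and the asymptotics in [4, Section 9.7].

**(P1)** The functions $e_j$ form an orthonormal basis of eigenfunctions of $A$, with eigenvalues $\nu_j$. They are real, belong to $\mathcal S_+$, are entire of order $3/2$, and satisfy $e_j'(0)=1$.

**(P2)** For $\phi$ in the domain of $A$, integration by parts gives

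$$\|A\phi\|^2=\|\phi''\|^2+2\|\xi^{1/2}\phi'\|^2+\|\xi\phi\|^2.$$

**(P3)** If $g\in\mathcal S_+$ and $(g,e_j)=0$, then $(A-\nu_j)y=g$ has a solution $y\in\mathcal S_+$ with $y(0)=0$. It is given by

$$y(\xi)=\pi\,\mathrm{Ai}(\xi-\nu_j)\int_0^\xi \mathrm{Bi}(\xi'-\nu_j)g(\xi')\,d\xi'+\pi\,\mathrm{Bi}(\xi-\nu_j)\int_\xi^\infty \mathrm{Ai}(\xi'-\nu_j)g(\xi')\,d\xi'.$$

## Appendix A. From the flux to the field

**Lemma A.1.** *Let $|\sigma_0|\ge2$, and let $w$ be holomorphic for $\xi\in\mathbb C$ and $|\sigma-\sigma_0|<1$. Suppose that*

$$w_\sigma=(A-\nu_m)w-\frac1{5\sigma}Dw,\qquad w(0,\sigma)=0,\qquad |w_\xi(0,\sigma)-b|\le\frac M{|\sigma_0|}.$$

*Then $|w(\xi,\sigma_0)-be_m(\xi)|\le C/|\sigma_0|$ for $|\xi|\le L$, where $C$ depends only on $L,M,b$ and $m$.*

*Proof.* Write $e_m=\sum e_{m,n}\xi^n$ and $w-be_m=\sum y_n(\sigma)\xi^n$, with $y_{-1}=0$. By (P1), $|e_{m,n}|\le C(n!)^{-1/2}$. The equation gives

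$$(n+2)(n+1)y_{n+2}=-y_n'-\nu_my_n+y_{n-1}-\frac{n+1/2}{5\sigma}(y_n+be_{m,n}).$$

With $d=1-|\sigma-\sigma_0|$, we claim that for some $B\ge\max(1,M)$,

$$|y_n|\le|\sigma_0|^{-1}B^n(n!)^{-1/2}d^{-n/2}.$$

This is true for $n=0,1$. Suppose it holds up to $n+1$. We bound $y_n'$ by Cauchy's estimate on a disc of radius $d/(n+2)$. The right-hand side of the recursion is then at most

$$C(n+1)|\sigma_0|^{-1}B^n(n!)^{-1/2}d^{-n/2-1},$$

with $C$ independent of $B$ and $n$. The claim follows for $n+2$ if $B^2\ge C$. Summing the series at $\sigma=\sigma_0$ proves the lemma. ∎
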